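\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf\Large A Solution of the Gibbons Problem for the Abelian Higgs Equations
in Every Degree, with a Classification of Stable Solutions\footnotetext{2020
\emph{Mathematics Subject Classification}. Primary 35Q56; Secondary 35B08, 35B53, 58E15.
\endgraf\emph{Key words and phrases}. Abelian Higgs model, entire solution,
Gibbons conjecture, stable solution, Jacobi field.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
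\maketitle

\vspace{-1.2cm}
\begin{center}
\begin{minipage}{13.8cm}
{\small{\bf Abstract}\quad
Taubes [Comm. Math. Phys. 1980] classified the finite energy solutions $(u,A)$ of the
self-dual abelian Higgs equations on the plane. De Philippis, Halavati, and Pigati
conjectured that an entire solution of multiplicity one on $\R^2\times\R^{n-2}$ with
$$|u(x',y)|\to1\quad\text{as }|x'|\to\infty,\ \text{uniformly in }y,$$
is planar. They left open what to expect for higher multiplicity, where the analogous
statement for the Ginzburg--Landau equation is false. We prove the conclusion in every
dimension and every degree, assuming only subexponential growth of the curvature. We also
show that stable solutions with quadratic energy growth are planar in $\R^3$ and
holomorphic in $\R^4$. Both proofs rest on Caccioppoli-type estimates for the translation
Jacobi system. The first combines them with a monotonicity formula for the energy in excess
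of the topological bound, and the second with the matrix absolute value of the curvature.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction and main results}

The self-dual abelian Higgs model describes superconductors on the border between type I
and type II (see \cite{JT}). Since the work of Pigati and Stern \cite{PS}, it has also served
as the codimension two counterpart of the Allen--Cahn equation in the theory of minimal
submanifolds (see, for example, \cite{BdP,DHP,LMWW}). Its unknowns are a function
$u:\R^n\to\C$ and a real one-form $A=A_j\,dx_j$. With $D_j:=\partial_j-iA_j$ and
$F_{jk}:=\partial_jA_k-\partial_kA_j$, the energy density is
$$\en=\en(u,A):=|Du|^2+|F|^2+w^2,\qquad\text{where}\quad w:=\tfrac12\left(1-|u|^2\right),$$
and the Euler--Lagrange equations are
\begin{equation}\label{AH}
-D_jD_ju=wu\quad\text{and}\quad-\partial_jF_{jk}=\ip{iu}{D_ku}\quad\text{in }\R^n.
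\end{equation}
For $n=2$, Taubes \cite{T1,T2} showed that every finite energy solution satisfies, for one
choice of sign, the \emph{vortex equations}
\begin{equation}\label{vortex}
D_1u\pm iD_2u=0\quad\text{and}\quad F_{12}=\pm w,
\end{equation}
and that, up to gauge, the solutions of degree $d$ are parametrized by $|d|$ arbitrary
unordered points of the plane.

Write $x=(x',y)\in\R^2\times\R^{n-2}$, and call $(u,A)$ \emph{two-dimensional} if it is gauge
equivalent to the pull-back of a planar pair under $x\mapsto x'$. The \emph{Gibbons problem}
asks whether a solution must be two-dimensional when it has the asymptotic property
\begin{equation}\label{limit}
\lim_{|x'|\to\infty}\ \sup_{y\in\R^{n-2}}\big|1-|u(x',y)|\big|=0.
\end{equation}
For the Allen--Cahn equation, the corresponding conjecture was proved in \cite{BBG,BHM,Fa}.
For the Ginzburg--Landau equation without magnetic field, the question was raised by Brezis,
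and D\'avila, del Pino, Medina, and Rodiac \cite{DDMR} answered it negatively by constructing
helical solutions in $\R^3$ of every degree $d\ge2$. For \eqref{AH}, De Philippis, Halavati,
and Pigati \cite{DHP} conjectured a positive answer for solutions of multiplicity one, that
is, with the energy growth of a single flat vortex. They proved that such solutions are flat,
even without \eqref{limit}, if $n\le4$ or if they are local minimizers. In view of
\cite{DDMR}, they left open whether this rigidity persists for higher multiplicity.

Our first result solves the Gibbons problem for \eqref{AH} in all dimensions and all degrees.

\begin{theorem}\label{thm1}
Let $n\ge3$, and let $(u,A)$ be a smooth solution to \eqref{AH} satisfying \eqref{limit} and
\begin{equation}\label{subexp}
e^{-\varepsilon|x|}|F|\in L^2(\R^n)\quad\text{for every }\varepsilon\in(0,\infty).
\end{equation}
Then $(u,A)$ is two-dimensional. More precisely, it is gauge equivalent to the pull-back of a
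finite energy solution to \eqref{vortex}.
\end{theorem}

Condition \eqref{subexp} holds if $F$ is bounded or if the energy grows at most polynomially.
Thus Theorem \ref{thm1} contains the conjecture of \cite{DHP}. We do not know whether
\eqref{subexp} can be omitted.

Our second result replaces \eqref{limit} by stability. A solution is \emph{stable} if the
second variation of the energy is nonnegative on smooth compactly supported variations. It is
a \emph{local minimizer} if no such variation lowers the energy. We consider the first order
system
\begin{equation}\label{holo}
\begin{gathered}
D_1u+iD_2u=0,\qquad D_3u+iD_4u=0,\\
F_{12}+F_{34}=w,\qquad F_{13}=F_{24},\qquad F_{14}=-F_{23}.
\end{gathered}
\end{equation}
For $n=4$, these are the vortex equations on $\C^2$ (see \cite{Bra}). For $n=3$, we
\emph{always} set $D_4u:=0$ and $F_{j4}:=0$. Then \eqref{holo} says that $(u,A)$ is a
two-dimensional solution to \eqref{vortex} (see Lemma \ref{gauge}).

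\begin{theorem}\label{thm2}
Let $n\in\{3,4\}$, and let $(u,A)$ be a smooth solution to \eqref{AH} such that
\begin{equation}\label{quad}
\sup_{R\ge1}\frac1{R^2}\int_{B_R}\en\,dx<\infty.
\end{equation}
Then the following statements are equivalent.
\begin{itemize}
\item[\rm(i)] $(u,A)$ is stable.
\item[\rm(ii)] $(u,A)$ satisfies \eqref{holo} after an orthogonal change of coordinates.
\item[\rm(iii)] $(u,A)$ is a local minimizer.
\end{itemize}
\end{theorem}

For $n=3$, this is a counterpart of the theorem of Ambrosio and Cabr\'e \cite{AC} on De
Giorgi's conjecture. For $n=4$, it is a counterpart of Micallef's theorem \cite{Mi} that
complete, oriented, parabolic, stable minimal surfaces in $\R^4$ are holomorphic. The closest
results known to us are those of \cite{DHP} for multiplicity one, of Cheng \cite{Ch} for
stable solutions on the round two-sphere and on flat two-tori, and of Liu and Zhao \cite{LZ}
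for stable planar solutions without magnetic field.

Our starting point is the solution of Brezis' Open Problem 2.5 \cite{Bre} by Lin, Yang, Yang,
Yuan, and Zhang \cite{LYYYZ}; that problem was solved independently by Chen, Wei, Yan, and
Yang \cite{CWYY}. Their idea is to study the translation derivatives of the solution. These
solve a linear Jacobi system that is coercive where $|u|$ is near one, which yields a
Caccioppoli-type inequality and then a Morrey-type decay, with no integrability assumed. For
\eqref{AH}, the translation Jacobi fields are the pairs $(D_ku,F_{kj}\,dx_j)$.

The proof of Theorem \ref{thm1} has three steps.
\begin{itemize}
\item[(a)] The Jacobi system turns \eqref{limit} into a uniform energy bound on the slices
$\R^2\times\{y\}$.
\item[(b)] Let $E(t)$ be the Gaussian average, at scale $\sqrt t$, of the slice energy minus
its topological lower bound. Then $tE(t)$ is nondecreasing.
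\item[(c)] A second moment identity and a Caccioppoli-type inequality give the Morrey-type
decay $\int_1^\infty E(t)\,dt<\infty$.
\end{itemize}
Steps (b) and (c) force $E\equiv0$. The Gaussian averages replace the Kelvin inversion of
\cite{LYYYZ}, whose use there depends on dimension two. In Theorem \ref{thm2}, stability
replaces coercivity. We multiply $D_ku$ by $i$, replace the matrix $F$ by $-(F^TF)^{1/2}$, and
show that the resulting pairs are again Jacobi fields.

Several other ingredients are known. Identities and pointwise bounds of the kind in Sections
\ref{s2} and \ref{s3}, as well as the stress tensor, appear in \cite{JT,PS}, where the energy is
assumed to be controlled. The decompositions of the energy into squares are due to
Bogomol'nyi \cite{Bog} and Bradlow \cite{Bra}. Steps (b) and (c) imitate the Liouville theorem
for harmonic maps into a target with a convex function, with Gaussian weights as in \cite{St}.
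Twisting Jacobi fields by a complex structure goes back to \cite{BL,Mi,Ch}, and testing
stability with an absolute value goes back to \cite{SZ}. All the facts we need from these
works are proved below.

In Section \ref{s2}, we deduce both theorems from four propositions. Sections \ref{s3},
\ref{s4}, and \ref{s5} carry out steps (a), (b), and (c), respectively. Section \ref{s6}
treats stable solutions.

We finally fix some notation. The letters $C$ and $c$ denote positive constants that may
depend on $n$ and on the solution and may change between occurrences. We write $B_R(x)$ for
the open ball in $\R^n$, $B_R:=B_R(0)$, and
$\ip{\zeta_1}{\zeta_2}:=\operatorname{Re}(\zeta_1\overline{\zeta_2})$ for
$\zeta_1,\zeta_2\in\C$. Repeated indices are summed, with $j,k,l\in\{1,\dots,n\}$ and
$a,b\in\{3,\dots,n\}$. Two-forms are identified with antisymmetric matrices, and
$\tau\cdot F:=\sum_{j<k}\tau_{jk}F_{jk}$ and $|F|^2:=F\cdot F$. The Frobenius norm is denoted by
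$\|\cdot\|$, so that $\|F\|^2=2|F|^2$. We let $D'u:=(D_1u,D_2u)$, $D''u:=(D_3u,\dots,D_nu)$,
$F'':=(F_{ab})$, and $|F^\times|^2:=\sum_a(F_{a1}^2+F_{a2}^2)$. Thus
$|F|^2=F_{12}^2+|F^\times|^2+|F''|^2$. Lastly,
$$J_k:=\ip{iu}{D_ku},\qquad\Omega_{jk}:=2\ip{iD_ju}{D_ku},\qquad L:=-\Delta+|u|^2.$$

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s2}

We begin with two elementary lemmas.

\begin{lemma}\label{identities}
Every smooth pair $(u,A)$ satisfies
\begin{gather}
\Omega=dJ+|u|^2F,\qquad|D_ju\pm iD_ku|^2=|D_ju|^2+|D_ku|^2\mp\Omega_{jk},\label{Om}\\
|\Omega|\le|Du|^2,\qquad|\Omega_{12}|\le|D'u|^2,\qquad|\Omega''|\le|D''u|^2.\label{Ombound}
\end{gather}
If $(u,A)$ solves \eqref{AH}, then
\begin{equation}\label{Lw}
Lw=|Du|^2\quad\text{and}\quad LF_{jk}=\Omega_{jk}.
\end{equation}
\end{lemma}

\begin{proof}
The first identity in \eqref{Om} follows from $[D_j,D_k]=-iF_{jk}$, and the second from
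expanding the square. If $p$ and $p'$ are the real and the imaginary parts of $Du$, then
$\Omega=2p\wedge p'$, which gives \eqref{Ombound}. By \eqref{AH},
$$-\Delta w=|Du|^2+\ip{u}{D_jD_ju}=|Du|^2-|u|^2w.$$
The Bianchi identity $\partial_lF_{jk}=\partial_jF_{lk}-\partial_kF_{lj}$ and \eqref{AH} give
$-\Delta F=dJ=\Omega-|u|^2F$. This proves Lemma \ref{identities}.
\end{proof}

\begin{lemma}\label{gauge}
If $D''u$, $F^\times$, and $F''$ vanish on $\R^n$, then $(u,A)$ is two-dimensional.
\end{lemma}

\begin{proof}
Let $\gamma(x',y):=\int_0^1x_aA_a(x',sy)\,ds$. Since $\partial_jA_a=\partial_aA_j$, we have
$\partial_a\gamma=A_a$ and, for $j\in\{1,2\}$, $\partial_j\gamma=A_j(x',y)-A_j(x',0)$. Hence
$A-d\gamma$ is the pull-back of a planar one-form. Moreover,
$\partial_a(e^{-i\gamma}u)=e^{-i\gamma}D_au=0$. This proves Lemma \ref{gauge}.
\end{proof}

The next proposition, proved in Section \ref{s3}, shows that the slices have uniformly
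bounded energy.

\begin{proposition}\label{finite}
Let $(u,A)$ be as in Theorem \ref{thm1}. Then, on $\R^n$,
\begin{gather}
0\le w\le\tfrac12,\qquad|F|\le w,\qquad|F_{12}|+|F''|\le w,\qquad|Du|\le\sqrt3\,w,\label{bounds}\\
w\le Ce^{-|x'|/2}.\label{decay}
\end{gather}
Moreover, there is an integer $d$ such that $\int_{\R^2}F_{12}(x',y)\,dx'=2\pi d$ for every $y$.
\end{proposition}

Replacing $(u,A)$ by $(\overline u,-A)$ if necessary, we \emph{assume that $d\ge0$}. Define
$$\phi:=D_1u+iD_2u,\qquad h:=w-F_{12},\qquad h^*:=w+F_{12},\qquad z:=|\phi|^2+h^2.$$
By \eqref{bounds}, both $h$ and $h^*$ lie between $|F''|$ and $2w$. For $t\in(0,\infty)$, let
$$G_t(y):=(4\pi t)^{-\frac{n-2}2}e^{-\frac{|y|^2}{4t}}\quad\text{and}\quad
[f]_t:=\int_{\R^n}f(x)G_t(y)\,dx,$$
and define the \emph{excess}
\begin{equation}\label{excess}
E(t):=\left[z+|D''u|^2+|F^\times|^2+|F''|^2\right]_t.
\end{equation}
The following two propositions are proved in Sections \ref{s4} and \ref{s5}, respectively.

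\begin{proposition}\label{mono}
Let $(u,A)$ be as in Theorem \ref{thm1}, with $d\ge0$. Then $t\mapsto tE(t)$ is nondecreasing
on $(0,\infty)$.
\end{proposition}

\begin{proposition}\label{morrey}
Let $(u,A)$ be as in Theorem \ref{thm1}, with $d\ge0$. Then $\int_1^\infty E(t)\,dt<\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{mono}, $E(t)\ge E(1)/t$ for $t\ge1$. Proposition \ref{morrey} therefore
gives $E(1)=0$, so $\phi$, $h$, $D''u$, $F^\times$, and $F''$ all vanish on $\R^n$. By Lemma
\ref{gauge}, $(u,A)$ is two-dimensional. The planar pair solves \eqref{vortex} because
$\phi=0$ and $h=0$, and it has finite energy by \eqref{bounds} and \eqref{decay}. This proves
Theorem \ref{thm1}.
\end{proof}

We turn to stable solutions. The matrix $iF$ is Hermitian, and its absolute value
$M:=(F^TF)^{1/2}$ is real and symmetric. By the spectral theorem,
\begin{equation}\label{Mprop}
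M\pm iF\ge0\quad\text{and}\quad\|M\|=\|F\|.
\end{equation}
The following identity is proved in Section \ref{s6}.

\begin{proposition}\label{trace}
Let $(u,A)$ be as in Theorem \ref{thm2}. If $(u,A)$ is stable, then $\tr M=2w$ on $\R^n$.
\end{proposition}

We also need a Liouville lemma. For $R\ge2$, let $\eta_R:=1$ on $B_R$,
$\eta_R(x):=2-\log|x|/\log R$ on $B_{R^2}\setminus B_R$, and $\eta_R:=0$ elsewhere.

\begin{lemma}\label{liouville}
Let $(u,A)$ be as in Theorem \ref{thm2}. Then $\int_{\R^n}\en|\nabla\eta_R|^2\,dx\to0$ as
$R\to\infty$. Moreover, if $f$ is a locally Lipschitz weak solution to $Lf=0$ with
$f^2\le C\en$, then $f\equiv0$.
\end{lemma}

\begin{proof}
By \eqref{quad}, the integral of $\en|x|^{-2}$ over each dyadic annulus outside $B_1$ is at
most $C$. Hence $\int\en|\nabla\eta_R|^2\,dx\le C/\log R$. Testing $Lf=0$ with $\eta_R^2f$, we get
$$\int_{\R^n}\left(|\nabla(\eta_Rf)|^2+|u|^2\eta_R^2f^2\right)dx
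=\int_{\R^n}f^2|\nabla\eta_R|^2\,dx\to0.$$
Thus $f$ is constant and $uf\equiv0$. Finally, $u\not\equiv0$, since otherwise $\en\ge1/4$,
contrary to \eqref{quad}. This proves Lemma \ref{liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume (i). Choose orthonormal coordinates in which
$F(0)=\lambda_1\,dx_1\wedge dx_2+\lambda_2\,dx_3\wedge dx_4$ with $\lambda_1,\lambda_2\ge0$,
where $\lambda_2:=0$ if $n=3$. Then $\tr M(0)=2(\lambda_1+\lambda_2)$. Let
$H:=w-F_{12}-F_{34}$. Applying \eqref{Mprop} to the vector $(1,i,0,\dots,0)$, we obtain
$2F_{12}\le M_{11}+M_{22}$. In the same way, $2F_{34}\le M_{33}+M_{44}$ if $n=4$, while
$M_{33}\ge0$ if $n=3$. Proposition \ref{trace} now shows that $H\ge0$ and $H(0)=0$. By Lemma
\ref{identities},
$$LH=|D_1u+iD_2u|^2+|D_3u+iD_4u|^2\ge0.$$
The strong maximum principle gives $H\equiv0$, and hence $D_2u=iD_1u$ and $D_4u=iD_3u$. It
follows that $\Omega_{13}=\Omega_{24}$ and $\Omega_{14}=-\Omega_{23}$. By \eqref{Lw} and Lemma
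\ref{liouville}, the functions $F_{13}-F_{24}$ and $F_{14}+F_{23}$ vanish. Thus (ii) holds.

Assume (ii). By \eqref{Om} and $2w+|u|^2=1$, every smooth pair satisfies
\begin{align*}
\en={}&|D_1u+iD_2u|^2+|D_3u+iD_4u|^2+H^2+(F_{13}-F_{24})^2+(F_{14}+F_{23})^2\\
&+(F+dJ)_{12}+(F+dJ)_{34}-2(F_{12}F_{34}-F_{13}F_{24}+F_{14}F_{23}),
\end{align*}
where components with an index $4$ are zero if $n=3$. The second line is a divergence, because
$F+dJ=d(A+J)$ and $F\wedge F=d(A\wedge F)$. Its integral over a ball is therefore unchanged by
variations supported in that ball. The first line is nonnegative and vanishes for $(u,A)$.
This gives (iii), and (iii) clearly implies (i). This proves Theorem \ref{thm2}.
\end{proof}

\section{Translation Jacobi system and finite energy of the slices}\label{s3}

In this section, we prove Proposition \ref{finite}. We first differentiate \eqref{AH}.

\begin{lemma}\label{jacobi}
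Let $(u,A)$ be a smooth solution to \eqref{AH}, and let $\xi_k:=D_ku$. Then
\begin{equation}\label{J}
-D_jD_j\xi_k+\left(|u|^2-w\right)\xi_k+2iF_{kj}\xi_j=0\quad\text{and}\quad
LF_{kj}+2\ip{i\xi_j}{\xi_k}=0.
\end{equation}
\end{lemma}

\begin{proof}
The second equation is contained in \eqref{Lw}. Commuting derivatives twice and using
\eqref{AH}, we obtain
\begin{align*}
D_jD_j\xi_k&=D_k(D_jD_ju)-2iF_{jk}\xi_j-i(\partial_jF_{jk})u\\
&=-w\xi_k+\ip{u}{\xi_k}u+\ip{iu}{\xi_k}iu+2iF_{kj}\xi_j.
\end{align*}
The two middle terms add up to $|u|^2\xi_k$. This proves Lemma \ref{jacobi}.
\end{proof}

From here to the end of Section \ref{s5}, $(u,A)$ is as in Theorem \ref{thm1}. By
\eqref{limit}, we may fix $R_0\in(0,\infty)$ such that $|u|^2\ge4/5$, that is, $w\le1/10$,
whenever $|x'|\ge R_0$.

\begin{lemma}\label{comparison}
{\rm(i)} There is $c_0\in(0,1/4]$ such that, for every $y$ and every locally Lipschitz
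$f:\R^2\to\R$,
$$c_0\int_{\R^2}f^2\,dx'\le\int_{\R^2}\left(|\nabla f|^2+|u(x',y)|^2f^2\right)dx'.$$

{\rm(ii)} Let $v\in C(\R^n)$ satisfy $e^{-\varepsilon|x|}v\in L^2(\R^n)$ for every
$\varepsilon>0$. If $v$ is smooth and $Lv\le0$ on $\{v>0\}$, then $v\le0$ on $\R^n$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff supported in $\{|x'|<2R_0\}$ and equal to one on $\{|x'|\le R_0\}$. The
Poincar\'e inequality for $\chi f$ gives
$$\int_{|x'|\le R_0}f^2\,dx'\le C\int_{\R^2}|\nabla f|^2\,dx'+C\int_{|x'|\ge R_0}f^2\,dx',$$
which implies (i).

For (ii), let $\delta>0$ and $v_\delta:=\max\{v-\delta,0\}$. If $\eta$ is Lipschitz with
compact support, then $\eta^2v_\delta$ has compact support in $\{v>0\}$. Testing with this
function and using (i) on each slice, we obtain
$$c_0\int_{\R^n}\eta^2v_\delta^2\,dx
\le\int_{\R^n}\left(|\nabla(\eta v_\delta)|^2+|u|^2\eta^2v_\delta^2\right)dx
\le\int_{\R^n}v_\delta^2|\nabla\eta|^2\,dx.$$
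Take $\eta:=e^{-\varepsilon|x|}\max\{1-|x|/R,0\}$ and let $R\to\infty$. This yields
$(c_0-\varepsilon^2)\int e^{-2\varepsilon|x|}v_\delta^2\,dx\le0$. Choosing $\varepsilon^2<c_0$,
we get $v_\delta\equiv0$ for every $\delta>0$. This proves Lemma \ref{comparison}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
We first show that $|u|\le1$. By \eqref{Lw}, $v:=|u|^2-1$ satisfies $\Delta v\ge v^2+v$. The
function $\beta_R(x):=(4n+24)R^2(R^2-|x|^2)^{-2}$ satisfies $\Delta\beta_R\le\beta_R^2$ on $B_R$
and blows up on $\partial B_R$. Hence $v-\beta_R$ has no positive maximum, and so $v\le\beta_R$
on $B_R$. Letting $R\to\infty$ gives $0\le w\le1/2$.

Next, let $\tau$ be a constant two-form. Suppose that either $|\tau|\le1$ or
$\tau=\pm dx_1\wedge dx_2+\tau''$, where $\tau''$ involves only the $y$ variables and
$|\tau''|\le1$. By \eqref{Ombound} and \eqref{Lw},
$$L(\tau\cdot F-w)=\tau\cdot\Omega-|Du|^2\le0.$$
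Lemma \ref{comparison}(ii) and \eqref{subexp} give $\tau\cdot F\le w$. Maximizing over $\tau$ at
each point, we obtain $|F|\le w$ and $|F_{12}|+|F''|\le w$.

Now let $g:=|Du|$. Testing $Lw=g^2$ with translates of a fixed cutoff shows that
$\int_{B_1(x)}g^2\le C$ for all $x$. On $\{g>0\}$, we have
$|\nabla g|^2\le\sum_{j,k}|D_j\xi_k|^2$, and hence \eqref{J} gives
$$g\Delta g\ge\ip{\xi_k}{D_jD_j\xi_k}=\left(|u|^2-w\right)g^2-2F\cdot\Omega
\ge\left(|u|^2-3w\right)g^2.$$
Thus $L(g-\sqrt3\,w)\le3wg-\sqrt3\,g^2\le0$ on $\{g>\sqrt3\,w\}$. Lemma \ref{comparison}(ii)
yields $g\le\sqrt3\,w$, which completes the proof of \eqref{bounds}.

For $|x'|\ge R_0$, it follows that $\Delta w=|u|^2w-g^2\ge(1-5w)w\ge w/2$. Given $\delta>0$,
consider
$$\widetilde v:=w-e^{(R_0-|x'|)/2}-\delta\sum_{j=1}^n\cosh(x_j/2).$$
This function is negative for $|x'|\le R_0$, tends to $-\infty$ at infinity, and satisfies
$\Delta\widetilde v\ge\widetilde v/2$ for $|x'|>R_0$. Hence $\widetilde v\le0$, and letting
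$\delta\to0$ gives \eqref{decay}.

Finally, let $d$ be the winding number of $u(\cdot,y)$ on the circle $|x'|=r$, where
$r\ge R_0$. By continuity, it depends on neither $r$ nor $y$. For a local argument $\theta$ of
$u$, we have $A=d\theta-J/|u|^2$, and $J$ decays exponentially in $|x'|$. Stokes' theorem then
gives $\int_{\R^2}F_{12}\,dx'=2\pi d$. This proves Proposition \ref{finite}.
\end{proof}

\section{Stress tensor and monotonicity of the excess}\label{s4}

In this section, we prove Proposition \ref{mono}. Define the \emph{stress tensor} by
$$T_{jk}:=\en\,\delta_{jk}-2P_{jk},\qquad\text{where}\quad
P_{jk}:=\ip{D_ju}{D_ku}+F_{jl}F_{kl}.$$
The matrix $P$ is symmetric and nonnegative. By Proposition \ref{finite},
$\en+\|T\|\le Ce^{-|x'|}$.

\begin{lemma}\label{stress}
Let $X$ be a smooth vector field with $e^{-|x'|}(|X|+\|\nabla X\|)\in L^1(\R^n)$. Then
$\int_{\R^n}T_{jk}\partial_jX_k\,dx=0$.
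\end{lemma}

\begin{proof}
From \eqref{AH}, $[D_j,D_k]=-iF_{jk}$, and the Bianchi identity, we obtain
\begin{align*}
\partial_j\ip{D_ju}{D_ku}&=\tfrac12\partial_k\left(|Du|^2+w^2\right)-F_{jk}J_j,\\
\partial_j(F_{jl}F_{kl})&=\tfrac12\partial_k|F|^2-F_{kl}J_l.
\end{align*}
The terms containing $J$ cancel in the sum, so $\partial_jT_{jk}=0$. We multiply by
$\chi(x/R)X_k$, where $\chi$ is a cutoff equal to one near the origin, integrate by parts, and
let $R\to\infty$. This proves Lemma \ref{stress}.
\end{proof}

Let
$$\kappa:=P_{aa}=|D''u|^2+|F^\times|^2+2|F''|^2.$$
We have $\partial_tG_t=\Delta G_t$ and
$\partial_a\partial_bG_t=(\frac{x_ax_b}{4t^2}-\frac{\delta_{ab}}{2t})G_t$. Since $P\ge0$, it
follows that
\begin{equation}\label{TG}
T_{ab}\,\partial_a\partial_bG_t\le\en\,\partial_tG_t+\frac\kappa t\,G_t.
\end{equation}

\begin{proof}[Proof of Proposition \ref{mono}]
By \eqref{Om},
$$|D'u|^2+F_{12}^2+w^2=z+F_{12}+\partial_1J_2-\partial_2J_1.$$
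Integrating over each slice and using Proposition \ref{finite}, we find that
$[\en]_t=2\pi d+E(t)$. Lemma \ref{stress} with $X:=(0,\nabla_yG_t)$ and \eqref{TG} now give
$0\le E'(t)+[\kappa]_t/t$. Therefore, by \eqref{excess},
$$\frac{d}{dt}\big(tE(t)\big)\ge E(t)-[\kappa]_t=\left[|\phi|^2+h^2-|F''|^2\right]_t.$$
The right-hand side is nonnegative because $|F''|\le h$. This proves Proposition \ref{mono}.
\end{proof}

\section{Morrey-type decay of the excess}\label{s5}

In this section, we prove Proposition \ref{morrey}. Recall that $d\ge0$, and let
$$q:=|D''u|^2+|F''|^2+hh^*.$$
A direct computation gives $T_{11}+T_{22}=2q$. Since $|F|\le w$, we have
$hh^*=w^2-F_{12}^2\ge|F^\times|^2+|F''|^2$. Hence
\begin{equation}\label{qk}
0\le\kappa\le q\le Ce^{-|x'|}.
\end{equation}
We first control $q$ by the second moment of the energy.

\begin{lemma}\label{moment}
One has $\int_1^\infty[q]_t\,dt<\infty$.
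\end{lemma}

\begin{proof}
Apply Lemma \ref{stress} to $X:=(G_tx',-\frac12|x'|^2\nabla_yG_t)$. The mixed terms cancel
because $T$ is symmetric. With $\mu(t):=[\,|x'|^2\en\,]_t$, we deduce from \eqref{TG} and
\eqref{qk} that
$$4[q]_t=\int_{\R^n}|x'|^2T_{ab}\,\partial_a\partial_bG_t\,dx
\le\mu'(t)+\frac1t\left[|x'|^2q\right]_t.$$
Since $|x'|^2/t\le1+|x'|^4/t^2$ and $[\,|x'|^4q\,]_t\le C$, this gives
$3[q]_t\le\mu'(t)+Ct^{-2}$. The function $\mu$ is bounded by Proposition \ref{finite}.
Integrating in $t$ proves Lemma \ref{moment}.
\end{proof}

It remains to control $z$ by $q$. The sign of $d$ enters through the following lemma.

\begin{lemma}\label{sign}
There is $c_1\in(0,\infty)$ such that $h^*\ge c_1$ on the set $\{h\ge1/12\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{identities} and \eqref{bounds}, $h^*$ is nonnegative, $h^*$ and $\Delta h^*$ are
bounded, and $\Delta h^*\le|u|^2h^*\le h^*$. Let $K_s$ be the heat kernel of $\R^n$. Then
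$s\mapsto e^{-s}K_s*h^*$ is nonincreasing, and so
\begin{equation}\label{heat}
h^*\ge e^{-1}K_1*h^*\quad\text{on }\R^n.
\end{equation}

Suppose that $h\ge1/12$ at $x_0=(x_0',y_0)$. Then $w(x_0)\ge1/24$. Since
$|\nabla w|\le|Du|\le1$, we have $w\ge1/48$ on $B_{1/48}(x_0)$. As $d\ge0$, it follows that,
whenever $|y-y_0|<1/96$,
$$\int_{\R^2}h^*(x',y)\,dx'=\int_{\R^2}w(x',y)\,dx'+2\pi d\ge\frac{\pi}{48\cdot96^2}=:2c_2.$$
By \eqref{decay}, there is $\Lambda\ge1$, independent of $x_0$, such that $w<1/24$ for
$|x'|\ge\Lambda$ and $\int_{|x'|>\Lambda}h^*\,dx'\le c_2$ for every $y$. In particular,
$|x_0'|<\Lambda$. The set $\{|x'|\le\Lambda,\ |y-y_0|<1/96\}$ is therefore contained in
$B_{3\Lambda}(x_0)$, and the integral of $h^*$ over this set has a positive lower bound
independent of $x_0$. Since $K_1\ge c$ on $B_{3\Lambda}$, Lemma \ref{sign} follows from
\eqref{heat}.
\end{proof}

We now derive the Caccioppoli-type inequality from the Jacobi system.

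\begin{lemma}\label{caccioppoli}
Let $c_0$ be as in Lemma \ref{comparison}. Then, for every $t\in(0,\infty)$,
$$c_0[z]_t\le\frac12\frac{d}{dt}[z]_t+C[q]_t.$$
\end{lemma}

\begin{proof}
Add the first equation of \eqref{J} for $k=1$ to $i$ times the same equation for $k=2$. This
gives
$$-D_jD_j\phi+\left(|u|^2-w+2F_{12}\right)\phi=2i(F_{a1}+iF_{a2})D_au.$$
Here $|u|^2-w+2F_{12}=1-w-2h\ge\frac12-2h$. The right-hand side has modulus at most
$2|F^\times||D''u|\le q$, and $|\phi|^2\le2|Du|^2\le3/2$. Therefore
$$\tfrac12\Delta|\phi|^2\ge\left(\tfrac12-2h\right)|\phi|^2-2q.$$
By Lemma \ref{identities}, $Lh=|\phi|^2+|D''u|^2$. Since $0\le h\le1$, we also have
$$\tfrac12\Delta h^2\ge|\nabla h|^2+|u|^2h^2-h|\phi|^2-q.$$
Where $h\le1/12$, we have $3h|\phi|^2\le\frac14|\phi|^2$. Elsewhere, Lemma \ref{sign} gives
$3h|\phi|^2\le\frac9{2c_1}hh^*\le Cq$. Adding the two inequalities, we conclude that
$$|\nabla h|^2+|u|^2h^2+\tfrac14|\phi|^2\le\tfrac12\Delta z+Cq\quad\text{on }\R^n.$$

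Multiply this by $\chi(x/R)G_t$, where $\chi$ is a nonnegative smooth cutoff equal to one near
the origin, and move the Laplacian onto this factor. Since $z\le Ce^{-|x'|}$, Fatou's lemma and
dominated convergence give, as $R\to\infty$,
$$\left[|\nabla h|^2+|u|^2h^2+\tfrac14|\phi|^2\right]_t
\le\frac12\int_{\R^n}z\,\Delta G_t\,dx+C[q]_t=\frac12\frac{d}{dt}[z]_t+C[q]_t.$$
By Lemma \ref{comparison}(i), applied to $h$ on each slice, the left-hand side is at least
$c_0[z]_t$. This proves Lemma \ref{caccioppoli}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{morrey}]
The function $t\mapsto[z]_t$ is bounded. Integrating the inequality of Lemma \ref{caccioppoli}
and using Lemma \ref{moment}, we obtain $\int_1^\infty[z]_t\,dt<\infty$. By \eqref{excess} and
\eqref{qk}, $E(t)\le[z]_t+[q]_t$. This proves Proposition \ref{morrey}.
\end{proof}

\section{Proof of Proposition \ref{trace}}\label{s6}

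In this section, $(u,A)$ is a stable solution as in Theorem \ref{thm2}, and $\xi_k:=D_ku$. Of
Sections \ref{s3}--\ref{s5}, we use only Lemma \ref{jacobi}. For a compactly supported Lipschitz
pair $(v,\alpha):\R^n\to\C\times\R^n$, define
$$Q(v,\alpha):=\int_{\R^n}\left(|Dv|^2+|\nabla\alpha|^2+\left(|u|^2-w\right)|v|^2
+|u|^2|\alpha|^2+4\alpha_j\ip{i\xi_j}{v}\right)dx.$$

\begin{lemma}\label{Qpos}
The quadratic form $Q$ is nonnegative.
\end{lemma}

\begin{proof}
By density, we may assume that $(v,\alpha)$ is smooth. The integral of the coefficient of $s^2$
in $\en(u+sv,A+s\alpha)$ is
$$Q_0(v,\alpha):=\int_{\R^n}\left(|Dv-i\alpha u|^2+2\alpha_j\ip{i\xi_j}{v}+|d\alpha|^2
+\ip{u}{v}^2-w|v|^2\right)dx,$$
which is nonnegative by stability. Integration by parts gives
\begin{align*}
-2\int\alpha_j\ip{D_jv}{iu}\,dx
&=2\int\left((\operatorname{div}\alpha)\ip{iu}{v}+\alpha_j\ip{i\xi_j}{v}\right)dx,\\
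\int|d\alpha|^2\,dx&=\int\left(|\nabla\alpha|^2-(\operatorname{div}\alpha)^2\right)dx.
\end{align*}
Since $\ip{u}{v}^2+\ip{iu}{v}^2=|u|^2|v|^2$, we obtain
$$Q(v,\alpha)=Q_0(v,\alpha)+\int_{\R^n}\left(\operatorname{div}\alpha-\ip{iu}{v}\right)^2dx.$$
This proves Lemma \ref{Qpos}.
\end{proof}

For $k\in\{1,\dots,n\}$, define the translation field and its twisted version by
$$\psi_k:=\left(\xi_k,(F_{kj})_{j=1}^n\right)\quad\text{and}\quad
\widetilde\psi_k:=\left(i\xi_k,(-M_{kj})_{j=1}^n\right).$$

\begin{lemma}\label{twist}
The matrix field $M$ is locally Lipschitz. For every real-valued Lipschitz function $\eta$ with
compact support,
$$\sum_{k=1}^nQ(\eta\widetilde\psi_k)\le\sum_{k=1}^nQ(\eta\psi_k)
=\int_{\R^n}\left(|Du|^2+2|F|^2\right)|\nabla\eta|^2\,dx.$$
\end{lemma}

\begin{proof}
System \eqref{J} says that $\psi_k$ solves the Euler--Lagrange system of $Q$. Testing it with
$\eta^2\psi_k$ gives $Q(\eta\psi_k)=\int|\psi_k|^2|\nabla\eta|^2\,dx$, and summing over $k$ gives
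the equality.

To prove the inequality, we recall a standard fact. Let $Y$ and $Z$ be Hermitian matrices with
orthonormal eigenvectors $p_j$ and $p_k'$ and eigenvalues $\sigma_j$ and $\sigma_k'$,
respectively. Then
$$\big\|\,|Y|-|Z|\,\big\|^2=\sum_{j,k}\left(|\sigma_j|-|\sigma'_k|\right)^2|p_j^*p'_k|^2
\le\sum_{j,k}\left(\sigma_j-\sigma'_k\right)^2|p_j^*p'_k|^2=\|Y-Z\|^2.$$
Apply this to the values of $iF$ at two points. It follows that $M$ is locally Lipschitz and
that $\|\partial_lM\|\le\|\partial_lF\|$ almost everywhere, for each $l$. Moreover,
$$\|\partial_l(\eta M)\|^2=\eta^2\|\partial_lM\|^2+\eta\,\partial_l\eta\,\partial_l\|M\|^2
+(\partial_l\eta)^2\|M\|^2\qquad\text{(no sum over $l$)},$$
and the same formula holds for $F$. Since $\|M\|=\|F\|$, we obtain
$\|\partial_l(\eta M)\|\le\|\partial_l(\eta F)\|$ almost everywhere.

After summation over $k$, the first, third, and fourth terms of $Q$ agree for the two families,
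and we have just compared the second terms. Regarding $\xi$ as a column vector, the sum of the
last terms is $-4\eta^2\xi^*M\xi$ for the family $\eta\widetilde\psi_k$ and
$4\eta^2\xi^*(iF)\xi$ for the family $\eta\psi_k$. By \eqref{Mprop}, the former does not exceed
the latter. This proves Lemma \ref{twist}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
By Lemmas \ref{liouville}, \ref{Qpos}, and \ref{twist}, $Q(\eta_R\widetilde\psi_k)\to0$ as
$R\to\infty$, for every $k$. Fix $k$ and $\chi\in C_{\rm c}^\infty(\R^n)$, and let
$\zeta:=(0,\chi\,dx_k)$. Let $\mathcal B$ be the symmetric bilinear form associated with $Q$.
Since $Q\ge0$, the Cauchy--Schwarz inequality gives
$$\mathcal B(\eta_R\widetilde\psi_k,\zeta)^2\le Q(\eta_R\widetilde\psi_k)\,Q(\zeta)\to0.$$
The left-hand side is independent of $R$ once $B_R$ contains the support of $\chi$, so it
vanishes. This means that
$$\int_{\R^n}\left(\nabla M_{kk}\cdot\nabla\chi+|u|^2M_{kk}\chi\right)dx
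=2\int_{\R^n}|D_ku|^2\chi\,dx\qquad\text{(no sum over $k$)}.$$
Summing over $k$ and using \eqref{Lw}, we find that $f:=\tr M-2w$ is a locally Lipschitz weak
solution to $Lf=0$. Since $f^2\le C\en$, Lemma \ref{liouville} gives $f\equiv0$. This proves
Proposition \ref{trace}.
\end{proof}

\end{document}
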